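\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{\bf Polynomial bootstrapping of hitting-sets in every characteristic and at constant depth or: How to use a design one line at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agrawal, Forbes, Ghosh and Saxena (2017) showed that blackbox polynomial identity testing (PIT) for general circuits reduces to PIT for circuits of logarithmic arity. The strongest later form of this reduction is due to Guo, Kumar, Saptharishi and Solomon (2019). It says that removing a single point from the trivial hitting-set for small circuits of constant arity yields polynomial-size hitting-sets for VP. That theorem needs characteristic zero and circuits of unrestricted depth. In positive characteristic the best known conclusion was a hitting-set of size $s^{\exp(\exp(O(\log^* s)))}$.

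We remove both restrictions. First, over \emph{every} field, VP has explicit polynomial-size hitting-sets if and only if one point can be saved at constant arity, and also if and only if some explicit constant-arity family of degree $d$ needs circuits of size $d^{\Omega(1)}$. Second, again over every field, saving one point for \emph{univariate} circuits of size $d^\delta$ and depth $O(\Delta/\delta)$ yields polynomial-size hitting-sets for depth-$\Delta$ circuits of any arity. This is new even over $\Q$. In characteristic zero we also get a tradeoff for all arities up to logarithmic.

All three results use one construction: tabulate a hard polynomial on a grid, and run the Nisan--Wigderson generator, with a boolean seed, on every axis-parallel line of the table.
\end{abstract}

\section{Introduction}

Polynomial Identity Testing (PIT) asks whether a given arithmetic circuit computes zero. For us a circuit over a field is a directed acyclic graph, possibly with parallel edges. Its leaves carry variables or constants, its other nodes are $+$ and $\times$ gates of unbounded fan-in, and its edges may carry scalars. The \emph{size} is the number of nodes and edges, the \emph{depth} is the length of a longest path, and the \emph{arity} is the number of variables. By \emph{degree} we always mean that of the output polynomial. Families with polynomially bounded size, arity and degree form the class VP.

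A \emph{hitting-set} for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. For arity $m$ and individual degree less than $d$, a grid of $d^m$ points is a hitting-set, which we call the trivial one. Circuits of size and degree $s$ have hitting-sets of size $\poly(s)$ \cite{HS80}. Constructing them in polynomial time is the blackbox PIT problem. It is tied to circuit lower bounds in both directions \cite{HS80,KI04,Agr05}.

Polynomial-size constructions are known for restricted models, most recently for polynomials with a small partial derivative space \cite{BLM26}. For circuits of arbitrary constant depth the known constructions are subexponential \cite{LST21,AF22}. A parallel line of work asks how small a special case must be solved before the general problem follows.

Agrawal, Forbes, Ghosh and Saxena \cite{AFGS17} showed that the arity can be taken very small. They proved that poly-time hitting-sets for \emph{tiny} diagonal depth-$4$ circuits, which have arity $O(\log s)$, give quasipolynomial hitting-sets for VP. They also proved that $\poly(sd2^n)$-time hitting-sets for all size-$s$ degree-$d$ arity-$n$ circuits give polynomial ones. Agrawal, Ghosh and Saxena \cite{AGS19} iterated the reduction down to constant arity, and named the phenomenon \emph{bootstrapping}. Kumar, Saptharishi and Tengse \cite{KST23} weakened the hypothesis to a hitting-set of size $s^{n-\varepsilon}$ for a constant arity $n\ge2$, and covered formulas and branching programs too. Both iterations end at size $s^{\exp(\exp(O(\log^* s)))}$.

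Guo, Kumar, Saptharishi and Solomon \cite{GKSS22} reached polynomial size, from the hypothesis that one point of the trivial hitting-set can be saved. Their generator consists of derivatives of a hard polynomial, and their analysis recovers that polynomial one homogeneous component at a time. This has two costs. The characteristic must be zero, and the recovered circuit is deep even if the tested circuit is shallow. In characteristic $p$, Andrews \cite{And20} derived size $s^{\exp(\exp(O(\log^* s)))}$ from constant-arity hardness. At constant depth, the factoring theorem of Bhattacharjee et al.\ \cite{BKR25} turns exponential hardness into size $s^{O(\log s)}$. To our knowledge, no polynomial-size bootstrapping theorem was known in either setting. We prove one in both.

\subsection{Main results}

Fix a field $\F$. A family of point sets or polynomials is \emph{explicit} if a deterministic Turing machine lists the points, or all the coefficients, in time polynomial in the index ($s$ or $d$). In particular, an explicit hitting-set has polynomial size. The listed elements lie in a field $\LL$. In characteristic zero, $\LL=\Q$. In characteristic $p$, it is a finite subfield of $\overline{\F}$ that the machine also outputs.

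The circuits that are hit, or against which hardness is claimed, may use all constants of the compositum $\F\LL$. This is just $\F$ when $\LL\subseteq\F$. Some such convention is needed, since one point of large degree over $\F_2$ hits every low-degree univariate in $\F_2[x]$.

\begin{theorem}[Every field]\label{thm-main1}
Over any field $\F$ the following are equivalent.
\begin{enumerate}
\item[(a)] For some constants $m\ge1$, $0<\delta\le1$ and all large $d$, there is an explicit hitting-set of fewer than $d^m$ points for the arity-$m$ polynomials of individual degree $<d$ that have circuits of size $\le d^\delta$.
\item[(b)] For some constants $m\ge1$, $0<\delta\le1$, there is an explicit family $\{P_d\}$ of arity $m$ and individual degree $<d$ such that, for all large $d$, $P_d$ has no circuit of size $\le d^\delta$.
\item[(c)] There are explicit hitting-sets, of size $\poly(s)$, for the circuits whose size, degree and arity are at most $s$.
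\end{enumerate}
\end{theorem}

In characteristic zero this is the theorem of \cite{GKSS22}. In every positive characteristic it replaces the exponent $\exp(\exp(O(\log^* s)))$ of \cite{AGS19,KST23,And20} by a constant. Hypothesis (a) is also implied by the $\poly(sd2^n)$ hypothesis of \cite{AFGS17} and by the $s^{n-\varepsilon}$ hypothesis for circuits of \cite{KST23}.

The main theorem of \cite{AFGS17} restricts the depth as well as the arity. The next theorem does the same and has a polynomial conclusion.

\begin{theorem}[Constant depth]\label{thm-main2}
There is an absolute constant $c_0$ with the following property. Let $\F$ be any field, and let $m,\Delta\ge1$ and $0<\delta\le1$ be constants. Suppose that, for all large $d$, there is an explicit hitting-set of fewer than $d^m$ points for the arity-$m$ polynomials of individual degree $<d$ that have circuits of size $\le d^\delta$ and depth $\le c_0m^2\Delta/\delta$. Then there are explicit hitting-sets, of size $\poly(s)$, for the depth-$\Delta$ circuits whose size and arity are at most $s$.
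\end{theorem}

For $m=1$ the hypothesis asks for $d-1$ field elements that are not all roots of any nonzero small shallow univariate circuit of degree $<d$. With $\Delta=4$ and $\F=\Q$, the conclusion covers the tiny diagonal depth-$4$ model. So this univariate hypothesis yields all the consequences of the main theorem of \cite{AFGS17}, and in addition a complete derandomization of depth $4$. The depth that we assume is a constant larger than $4$, and we do not improve the quasipolynomial bound that follows from the depth-$4$ hypothesis itself.

The construction also handles growing arity.

\begin{theorem}[All arities]\label{thm-main3}
For every $0<\delta\le1$ there are $\varepsilon>0$ and $m_0$ with the following property. Let $\F$ have characteristic zero, $m\ge m_0$, $d\ge2$, $N:=d^m$ and $s:=\lfloor N^\varepsilon\rfloor\ge2$. Let $P\in\Q[x_1,\ldots,x_m]$ have individual degree $<d$ and no circuit over $\F$ of size $\le N^\delta$. Then the circuits whose size, degree and arity are at most $s$ have a hitting-set of size $s^{O_\delta(m)}$. It is computable from $P$ in time polynomial in $s^m$ and the bit-length of $P$.
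\end{theorem}

For $d=2$ this is the $s^{O(\log s)}$ bound of Kabanets and Impagliazzo \cite{KI04}. The analysis in \cite{GKSS22} loses a factor $n^{O(m)}$ for tested arity $n$, and is applied there for $m=o(\sqrt{\log d})$. Thm.\ref{thm-main3} needs no relation between $m$ and $d$.

\subsection{Proof ideas}

Let $P$ be a hard polynomial in $k$ variables of individual degree $<d$, with $k$ a large constant. Fix a set $U$ of $\poly(s)$ field elements, and name them by bit strings. The values of $P$ on an axis-parallel line of the grid $U^k$ then form a table indexed by $O(\log s)$ bits. We feed each such table to the Nisan--Wigderson generator \cite{NW94}. The seed consists of $O(\log s)$ \emph{bits}, so there are $\poly(s)$ outputs in total. In \cite{KI04,AFGS17} the seed consists of $O(\log s)$ \emph{variables}, which is where the exponent $\log s$ comes from.

A boolean seed ordinarily lets one reconstruct only a function, whereas our assumption is about a formal polynomial. Using all parallel lines with the same seed overcomes this. If a circuit $C$ vanishes on all the outputs, then it vanishes formally in the other $k-1$ variables. So we may view the slices $P(x_1,\ldots,x_{k-1},u)$, $u\in U$, as the entries of a single table. A hybrid argument shows that $d$ of the slices are roots of polynomials built from $C$ and only $O(s^2)$ slices (Lem.\ref{lem-predict}). Any $d$ slices determine $P$. We recurse on the $O(s^2)$ slices, and obtain a circuit of size $s^{O(k)}d^{O(1)}$ (Lem.\ref{lem-recon}). The exponent of $d$ does not depend on $k$, so for large $k$ this contradicts hardness $d^{\Omega(k)}$.

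The recursion has only $k$ rounds, and this gives both improvements. Each round adds $\Delta+3$ to the depth. In characteristic $p$ each round returns a $q$-th power of what we want, for a $p$-power $q\le s$. We carry these powers along, and take a single root of order $q^{k-1}=\poly(s)$ at the end.

Several ingredients are borrowed. Running the Nisan--Wigderson generator on a codeword is the idea of Trevisan's extractor \cite{Tre01}. Recovering a polynomial one direction at a time is in the spirit of Shaltiel and Umans \cite{SU05}, and treating the predicted value as a root is from \cite{KI04}. Lem.\ref{lem-root} is a form of Furstenberg's identity \cite{Fur67}, whose use at constant depth and in characteristic $p$ is due to \cite{BKR25}. Splitting variables to amplify hardness, and truncating only the newly added gates, are as in \cite{GKSS22}. Lem.\ref{lem-frob} is a constant-depth variant of Andrews' root extraction \cite{And20}. Our contribution is the hitting-set of Defn.\ref{def-H} and its reconstruction in a constant number of rounds.

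\section{A design on every line}\label{sec-design}

Logarithms are to base $2$. Let $\K$ be a field of characteristic $p$. When $p=0$, ``a power of $p$'' means the number $1$. For a power $\pi$ of $p$ and $f\in\K[\x]$, let $f^{(\pi)}$ be $f$ with every coefficient raised to the $\pi$-th power. The map $\alpha\mapsto\alpha^\pi$ is an injective ring homomorphism, which gives two facts.
\begin{enumerate}
\item[(F1)] $f^{(\pi)}$ has the same monomials as $f$, and $f(g_1,\ldots,g_n)^\pi=f^{(\pi)}(g_1^\pi,\ldots,g_n^\pi)$ for all polynomials $g_i$.
\item[(F2)] Raising every constant of a circuit for $f$ to the $\pi$-th power gives a circuit for $f^{(\pi)}$, of the same size and depth.
\end{enumerate}

\noindent{\bf Parameters.}
Fix integers $k,d,s\ge2$ and $w\ge1$, and put
$$h:=d^w,\qquad \mu:=\lceil\log(sh)\rceil,\qquad r:=\lceil\log s\rceil .$$
Let $q$ be the largest power of $p$ that is at most $s$. The variables $\x$ are divided into $k$ blocks $\x_1,\ldots,\x_k$ of $w$ variables each. Only Thm.\ref{thm-main3} needs $w>1$.

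\begin{lemma}[Nisan--Wigderson design \cite{NW94}]\label{lem-design}
In time $\poly(s,2^\ell)$ one can construct sets $S_1,\ldots,S_s\subseteq[\ell]$, where $\ell\le7\mu^2/r$, such that $|S_j|=\mu$ and $|S_i\cap S_j|\le r$ for all $i\ne j$.

{\em (Proved in Sec.\ref{app}.)}
\end{lemma}

For $z\in\bits^\ell$, let $z_j\in\bits^\mu$ denote the restriction of $z$ to $S_j$. Fix $U\subseteq\K$ of size $2^\mu$ and a bijection $u:\bits^\mu\to U$, and put
$$\kappa(y):=\big(u(y),\,u(y)^d,\,\ldots,\,u(y)^{d^{w-1}}\big)\in\K^w .$$
Let $P\in\K[\x]$ have individual degree $<d$. For $i\in[k]$ and a tuple $\beta=(\beta_{i+1},\ldots,\beta_k)$ of strings in $\bits^\mu$, define the \emph{slice}
$$P_\beta:=P\big(\x_1,\ldots,\x_i,\kappa(\beta_{i+1}),\ldots,\kappa(\beta_k)\big).$$
We call $i$ the \emph{level} of $\beta$. The empty tuple has level $k$, and its slice is $P$. If $\beta$ has level $i\ge2$ and $y\in\bits^\mu$, then $(y,\beta)$ has level $i-1$.

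\begin{definition}[The hitting-set]\label{def-H}
$\calH(P)\subseteq\K^s$ consists of the points
$$\big(P_{(z_1,\beta)}(\alpha),\ \ldots,\ P_{(z_s,\beta)}(\alpha)\big),$$
for all $2\le i\le k$, all $\beta$ of level $i$, all $\alpha\in U^{w(i-1)}$ and all $z\in\bits^\ell$.
\end{definition}

Counting the choices gives
\begin{equation}\label{eqn-size}
|\calH(P)|\le k\cdot2^{\mu kw+\ell}.
\end{equation}

The following hybrid argument applies to any table whose entries are polynomials.

\begin{lemma}[Prediction]\label{lem-predict}
Let $|\K|>s$, and let $C\in\K[X_1,\ldots,X_s]$ be nonzero of degree $\le s$. Let $f:\bits^\mu\to\K[\x]$ satisfy $C(f(z_1),\ldots,f(z_s))=0$ for all $z\in\bits^\ell$. Then there are $B,G\subseteq\bits^\mu$, with $|B|\le2s^2$ and $|G|=h$, such that the following holds. For every $y\in G$, $f(y)$ is a root of a nonzero $R_y\in\K[\x][Y]$. This $R_y$ is obtained from $C$ by replacing one variable by $Y$, and each other variable by a constant or by some $f(b)$ with $b\in B$.
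\end{lemma}

\begin{proof}
For $0\le j\le s$, let $V_j$ be the set of those $z$ for which
$$C(f(z_1),\ldots,f(z_j),X_{j+1},\ldots,X_s)$$
is the zero polynomial. Then $\emptyset=V_0\subseteq V_1\subseteq\cdots\subseteq V_s=\bits^\ell$. So $|V_j\setminus V_{j-1}|\ge2^\ell/s$ for some $j\in[s]$. By averaging, we can fix the bits of $z$ outside $S_j$ so that at least $2^\mu/s\ge h$ values of $y=z_j$ put $z$ in $V_j\setminus V_{j-1}$. Let $G$ consist of $h$ of these values.

With those bits fixed, each $z_i$ with $i<j$ takes at most $2^{|S_i\cap S_j|}\le2^r\le2s$ values as $y$ varies. Let $B$ be the set of all these values. Then $|B|\le2s^2$.

Let $y\in G$, and let $z$ be the corresponding seed. Since $z\notin V_{j-1}$, the polynomial
$$C(f(z_1),\ldots,f(z_{j-1}),Y,X_{j+1},\ldots,X_s)$$
is nonzero. Its degree in $X_{j+1},\ldots,X_s$ is less than $|\K|$, so some substitution of constants for these variables keeps it nonzero. Call the result $R_y$. Since $z\in V_j$, we have $R_y(f(y))=0$.
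\end{proof}

\section{Reconstruction in $k$ rounds}\label{sec-recon}

We need a shallow formula for a root, valid for any multiplicity and any characteristic. It is essential that the formula use $R$ only through its values $R(\theta)$, so that gates computed earlier can be shared. The lemma adapts \cite{Fur67,BKR25}, and we prove it in the form that we use.

\begin{lemma}[Root formula]\label{lem-root}
Let $\mathbf a$ be a point over $\K$ and $\mm:=\langle\x-\mathbf a\rangle$. Let $R\in\K[\x][Y]$ have $Y$-degree $\le s$. Suppose that $R=(Y-f)^eW$, where $e\ge1$, $f\in\K[\x]$, $W\in\K[\x][Y]$ and $W(f)\notin\mm$. Let $E\ge1$, and let $T\subseteq\K$ be a finite set with $|T|>(E+1)s$. Then
$$f^q\equiv\Psi\big((R(\theta))_{\theta\in T}\big)\pmod{\mm^{E+1}},$$
where $\Psi$ is a sum of at most $(E+1)|T|+1$ products, each of at most $E+1$ affine forms over $\K$.
\end{lemma}

\begin{proof}
Put $f_0:=f(\mathbf a)$, $\varphi:=f-f_0\in\mm$ and $Z:=Y-f_0$. Write $e=q_0e_0$, where $q_0$ is a power of $p$ and $e_0\ne0$ in $\K$. Since $e\le s$, $q_0$ divides $q$. For a polynomial $g(Y)$, let $g'$ be the coefficient of $\eta^{q_0}$ in $g(Y+\eta)$ (a Hasse derivative). We have
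$$R(Y+\eta)=(Z^{q_0}-\varphi^{q_0}+\eta^{q_0})^{e_0}\,W(Y+\eta),$$
and therefore
$$R'=e_0(Z^{q_0}-\varphi^{q_0})^{e_0-1}W+(Z^{q_0}-\varphi^{q_0})^{e_0}W'.$$

Let $A:=\K[\x]/\mm^{E+1}$, and work in the ring $A((Z))$ of Laurent series. The constant term of $W$ in $Z$ is congruent to $W(f)$ modulo $\mm$, so $W$ is a unit of $A[[Z]]$. Since $\varphi$ is nilpotent, $Z^{q_0}-\varphi^{q_0}$ is a unit of $A((Z))$. Hence $R$ is a unit, and
$$\frac{R'}{R}=e_0\sum_{j\ge0}\varphi^{q_0j}Z^{-q_0(j+1)}+\frac{W'}{W}.$$
The last term has no negative powers of $Z$. Writing $[Z^n]$ for the coefficient of $Z^n$, and reading off the term $j=q/q_0$, we get
\begin{equation}\label{eqn-res}
e_0\,\varphi^q=[Z^{-q-q_0}]\,\frac{R'}{R}.
\end{equation}

Let $R_0\in\K[Y]$ be $R$ at $\x=\mathbf a$. It is nonzero because $W(f)\notin\mm$, so it is invertible in $\K((Z))$. The coefficients of $R_0-R$ lie in $\mm$. Thus
$$\frac{R'}{R}=\sum_{j=0}^{E}\frac{R'\,(R_0-R)^j}{R_0^{\,j+1}}.$$
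Each numerator has $Y$-degree at most $(E+1)s<|T|$. So it equals
$$\sum_{\theta\in T}R'(\theta)\,(R_0(\theta)-R(\theta))^j\,l_\theta(Y),$$
where the $l_\theta\in\K[Y]$ form the Lagrange basis for $T$. Put $\gamma_{j,\theta}:=e_0^{-1}[Z^{-q-q_0}]\big(l_\theta/R_0^{\,j+1}\big)$, which lies in $\K$. From Eqn.\ref{eqn-res} and $f^q=f_0^q+\varphi^q$ we obtain
$$f^q\equiv f_0^q+\sum_{j=0}^{E}\sum_{\theta\in T}\gamma_{j,\theta}\,R'(\theta)\,\big(R_0(\theta)-R(\theta)\big)^j\pmod{\mm^{E+1}}.$$
Finally, $R'=\sum_{\theta\in T}R(\theta)\,l_\theta'$. So each $R'(\theta)$ is a $\K$-linear form in the values of $R$ on $T$, and the right side has the required shape.
\end{proof}

We can now state the main technical lemma.

\begin{lemma}[Reconstruction]\label{lem-recon}
There is an absolute integer constant $c\ge1$ with the following property. Put
$$\Lambda:=h^2\,(wds^k)^c,\qquad Q:=q^{k-1},$$
and let $|\K|\ge\Lambda$. Let $C\in\K[X_1,\ldots,X_s]$ be nonzero of degree $\le s$, with a circuit of size $\le s$ and depth $\le\Delta$. If $C$ vanishes on $\calH(P)$, then $P^Q$ has a circuit over $\K$ of size $\le\Lambda$ and depth $\le2+(k-1)(\Delta+3)$.
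\end{lemma}

\begin{proof}
For $\beta$ of level $i$, put $g_\beta:=P_\beta^{\,q^{i-1}}$. All these polynomials have degree at most $E:=kwds^{k-1}$, and for the empty tuple $g_\beta=P^Q$. Note that $E\le wds^{2k}$. Hence any quantity of the form $(s^kE)^{O(1)}$ is less than $(wds^k)^c$ for a suitable absolute $c$.

\smallskip
{\em Step 1: a tree of slices.}
The root of the tree is the empty tuple, and nodes of level $1$ have no children. Let $\beta$ be a node of level $i\ge2$. Put $\pi:=q^{i-2}$ and $f(y):=g_{(y,\beta)}=P_{(y,\beta)}^{\,\pi}$.

For each seed $z$, consider $C(P_{(z_1,\beta)},\ldots,P_{(z_s,\beta)})\in\K[\x_1,\ldots,\x_{i-1}]$. Its individual degree is at most $s(d-1)<|U|$. By the definition of $\calH(P)$ it vanishes on $U^{w(i-1)}$, so it is the zero polynomial. Taking $\pi$-th powers, (F1) gives
$$C^{(\pi)}(f(z_1),\ldots,f(z_s))=0\qquad\text{for all }z.$$
Lem.\ref{lem-predict}, applied to $C^{(\pi)}$, gives sets $B_\beta,G_\beta$ and polynomials $R_{\beta,y}$. The children of $\beta$ are the tuples $(b,\beta)$ with $b\in B_\beta$. The whole tree has at most $(2s^2)^k\le s^{3k}$ nodes.

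If $g\in\K[\x_i]$ has individual degree $<d$, then $g(t,t^d,\ldots,t^{d^{w-1}})$ is a univariate of degree $<h$ with the same coefficients as $g$. So $g$ is determined linearly by its values at the $h$ points $\kappa(y)$, $y\in G_\beta$. Hence there are $\lambda_y\in\K[\x_i]$, of individual degree $<d$, with $P_\beta=\sum_{y\in G_\beta}\lambda_yP_{(y,\beta)}$. Raising this to the power $\pi q$ gives
\begin{equation}\label{eqn-interp}
g_\beta=\sum_{y\in G_\beta}\lambda_y^{\pi q}\,f(y)^q .
\end{equation}

{\em Step 2: one expansion point for the whole tree.}
For each node $\beta$ of level $\ge2$ and each $y\in G_\beta$, write $R_{\beta,y}=(Y-f(y))^eW$ with $e\ge1$ and $W(f(y))\ne0$. The polynomial $W(f(y))$ is the coefficient of $\eta^e$ in $R_{\beta,y}(f(y)+\eta)$, so its degree is at most $sE$. The product of all these nonzero polynomials has degree at most $s^{3k}h\cdot sE<|\K|$. Choose $\mathbf a\in\K^{kw}$ at which the product is nonzero, and let $\mm:=\langle\x-\mathbf a\rangle$.

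Fix $T\subseteq\K$ with $1\in T$ and $|T|=3sE^2+1$. Lem.\ref{lem-root} now applies to every $R_{\beta,y}$ and gives a polynomial $\Psi_{\beta,y}$. Define
\begin{equation}\label{eqn-phi}
\Phi_\beta:=\sum_{y\in G_\beta}\lambda_y^{\pi q}\cdot\Psi_{\beta,y}\big((R_{\beta,y}(\theta))_{\theta\in T}\big).
\end{equation}
By Eqn.\ref{eqn-interp}, $\Phi_\beta\equiv g_\beta\pmod{\mm^{E+1}}$. Also, $\deg\Phi_\beta\le E+(E+1)sE<|T|$.

\smallskip
{\em Step 3: truncation by linear combinations.}
For $\tau\in\K$ write $g[\tau]:=g(\mathbf a+\tau(\x-\mathbf a))$. The map $g\mapsto g[\tau]$ is a $\K$-algebra homomorphism. Let $\Phi_{\beta,j}$ be the part of $\Phi_\beta$ that is homogeneous of degree $j$ in $\x-\mathbf a$. Since $\deg g_\beta\le E$, we have
$$\Phi_\beta[\tau]=\sum_{j<|T|}\tau^j\Phi_{\beta,j},\qquad g_\beta[\tau]=\sum_{j\le E}\tau^j\Phi_{\beta,j}.$$
Inverting a Vandermonde matrix shows that each $g_\beta[\tau]$ is a $\K$-linear combination of the polynomials $\Phi_\beta[\tau']$, $\tau'\in T$.

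\smallskip
{\em Step 4: the circuit.}
We build one circuit from level $1$ upwards. For each node $\beta$ of level $i$ and each $\tau\in T$, it will have a gate computing $g_\beta[\tau]$ at depth at most $2+(i-1)(\Delta+3)$.

At level $1$, $g_\beta[\tau]$ is a polynomial in one block, of individual degree $<d$. So it has at most $h$ monomials, and has a depth-$2$ circuit of size $O(hE)$. The same bound holds for each $\lambda_y^{\pi q}[\tau]=(\lambda_y[\tau])^{\pi q}$. Indeed, by (F1) it has at most $h$ monomials, and its degree is at most $E$.

At a node $\beta$ of level $i\ge2$ we add the depth-$2$ circuits for $\lambda_y^{\pi q}[\tau]$, and then the following.
\begin{enumerate}
\item For each $y\in G_\beta$ and $\theta,\tau\in T$, a copy of the circuit for $C^{(\pi)}$ given by (F2), computing $R_{\beta,y}(\theta)[\tau]$. Its inputs are constants and the \emph{existing} gates $g_{(b,\beta)}[\tau]$, $b\in B_\beta$.
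\item A layer of sums, computing the affine forms of $\Psi_{\beta,y}$ on these values, for each $y$ and $\tau$.
\item A layer of products, computing the terms of $\Psi_{\beta,y}$, each with the extra factor $\lambda_y^{\pi q}[\tau]$.
\item A layer of sums, computing the $g_\beta[\tau]$. By Eqn.\ref{eqn-phi} and Step 3, these are linear combinations of the products just computed.
\end{enumerate}
This adds at most $\Delta+3$ to the depth. The depth-$2$ circuits add $O(h^2E|T|)$ to the size, and the four items add $h\cdot(sE)^{O(1)}$. Summing over at most $s^{3k}$ nodes gives size $h^2(s^kE)^{O(1)}\le\Lambda$. At the root, the gate for $\tau=1$ computes $P^Q$.
\end{proof}

\section{Constant arity-- Proof of Theorems \ref{thm-main1} and \ref{thm-main2}}\label{sec-const}

It remains to pass from $P^Q$ to $P$. Andrews \cite{And20} does this by splitting the value of each gate according to its exponents modulo $p$. We split modulo $Q$, and use interpolation to control the depth.

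\begin{lemma}[Undoing Frobenius]\label{lem-frob}
There is an absolute integer constant $c_1\ge1$ with the following property. Let $Q,\sigma\ge2$, $|\K|\ge\sigma Q$ and $f\in\K[x_1,\ldots,x_m]$. If $f(x_1^Q,\ldots,x_m^Q)$ has a circuit of size $\le\sigma$ and depth $\le\Delta$, then $f$ has a circuit of size $\le(\sigma Q)^{c_1m}$ and depth $\le5\Delta$.
\end{lemma}

\begin{proof}
Each polynomial $g$ can be written uniquely as $g=\sum_\nu x^\nu g_\nu(x_1^Q,\ldots,x_m^Q)$, where $\nu$ ranges over $\{0,\ldots,Q-1\}^m$. For each gate $g$ we compute all the $g_\nu(y)$, in new variables $y_1,\ldots,y_m$. At a leaf they are constants. At a sum gate they are added separately for each $\nu$.

Consider a product gate with inputs $g_1,\ldots,g_n$, where $n\le\sigma$ and the edge scalars are absorbed into the $g_j$. The polynomial
$$\prod_{j\in[n]}\Big(\sum_\nu X^\nu g_{j,\nu}(y)\Big)$$
has individual degree $<\sigma Q$ in $X=(X_1,\ldots,X_m)$. We evaluate it for $X$ in a grid of $(\sigma Q)^m$ points, using a sum layer and a product layer. Another sum layer interpolates its coefficients in $X$. We then replace each $X^{Q\nu'+\nu}$ by $y^{\nu'}X^\nu$ and collect the coefficient of $X^\nu$, which is $g_\nu(y)$. This takes a product layer and a sum layer.

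Thus each gate costs depth at most $5$ and size $(\sigma Q)^{O(m)}$. At the output gate, the component $\nu=\mathbf 0$ is $f(y)$.
\end{proof}

\noindent{\bf Splitting the variables.}
Given constants $m$ and $\delta$, and the target parameter $s$, we set
\begin{equation}\label{eqn-param}
t:=\lceil 2c_1(2c+4)m/\delta\rceil,\qquad k:=tm,\qquad w:=1,\qquad d:=s^k,\qquad D:=d^t .
\end{equation}
Then $D=\poly(s)$, and
$$2^\mu\le\Lambda=d^{2c+2},\qquad d^{(2c+4)c_1m}\le D^{\delta/2}.$$
Let $P^*$ have arity $m$ and individual degree $<D$. Writing its exponents in base $d$ gives a unique arity-$k$ polynomial $P$, of individual degree $<d$, such that
$$P^*(x_1,\ldots,x_m)=P\big(x_1,x_1^d,\ldots,x_1^{d^{t-1}},\ \ldots,\ x_m,x_m^d,\ldots,x_m^{d^{t-1}}\big).$$
Here $\mu\le(k+1)r$, so $\ell\le7(k+1)^2r$, and Eqn.\ref{eqn-size} gives $|\calH(P)|\le s^{O(k^2)}$. If $P^*$ and $U$ are explicit, then so is $\calH(P)$, since it is obtained from $\poly(s)$ evaluations of $P$ on $U^k$.

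\begin{lemma}[Hardness to hitting-set]\label{lem-core}
Let $s$ be large, with parameters as in Eqn.\ref{eqn-param}. Let $P^*$ have coefficients in $\LL$, which is $\Q$ or a finite field. Let $\K\supseteq\LL$ have at least $D^{\delta/2}$ elements. Suppose that a nonzero circuit over $\K$, with size, degree and arity at most $s$ and depth at most $\Delta$, vanishes on $\calH(P)$. Then $P^*$ has a circuit over $\K$ of size $\le D^{\delta/2}$ and depth $\le5k(\Delta+4)$.
\end{lemma}

\begin{proof}
Lem.\ref{lem-recon} gives a circuit for $P^Q$ of size $\le d^{2c+2}$, where $Q\le s^{k-1}\le d$. The powers $x_i^{d^j}$, $j<t$, can be computed in size $O(kd)$ by $t-1$ layers of product gates of fan-in $d$. Substituting them gives a circuit for $(P^*)^Q$ of size at most $\sigma:=d^{2c+3}$ and depth at most
$$2+(k-1)(\Delta+3)+t-1\le k(\Delta+4).$$
If $Q=1$ we are done.

Otherwise $\LL$ is finite. By (F1), the circuit computes $(P^*)^{(Q)}(x_1^Q,\ldots,x_m^Q)$. Choose a power $\pi$ of $p$ such that $Q\pi$ is a power of $|\LL|$. Then $(P^*)^{(Q\pi)}=P^*$. So (F2) gives a circuit for $P^*(x_1^Q,\ldots,x_m^Q)$ with the same size and depth. Since $\sigma Q\le d^{2c+4}\le|\K|$, Lem.\ref{lem-frob} applies. It gives a circuit for $P^*$ of size at most $d^{(2c+4)c_1m}\le D^{\delta/2}$ and depth at most $5k(\Delta+4)$.
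\end{proof}

For small finite fields we also use a standard simulation.

\begin{lemma}[Field descent \cite{Bur00,HY11}]\label{lem-descent}
Let $\K$ be an extension of $\K_0$ of degree $\rho$. If $f\in\K_0[\x]$ has a circuit of size $\sigma$ over $\K$, then it has one of size $O(\rho^3\sigma)$ over $\K_0$.

{\em (Proved in Sec.\ref{app}.)}
\end{lemma}

\begin{proof}[Proof of Thm.\ref{thm-main1}]
{\em (a) implies (b).} This is the annihilator argument of \cite{HS80,Agr05}. Vanishing on the given set imposes fewer than $d^m$ homogeneous linear conditions, over $\LL$, on the $d^m$ coefficients of a polynomial of individual degree $<d$. Gaussian elimination finds a nonzero solution $P_d$ in time $\poly(d)$. As the set does not hit $P_d$, this polynomial has no circuit of size $\le d^\delta$ over $\F\LL$.

\smallskip
{\em (b) implies (c).} It is enough to treat large $s$. Choose parameters by Eqn.\ref{eqn-param}, and let $P^*:=P_D$, with coefficients in $\LL$.

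If $|\LL|\ge D$, which includes the case $\LL=\Q$, put $\LL':=\LL$. Otherwise let $\LL'$ be the smallest extension of $\LL$ with at least $D$ elements. Then $|\LL'|<D^2$, so exhaustive search constructs $\LL'$ in time $\poly(s)$. In both cases $[\LL':\LL]\le\lceil\log D\rceil$. Take $U\subseteq\LL'$, with $U=\{1,\ldots,2^\mu\}$ in characteristic zero, and output $\calH(P)$. This set is explicit.

Suppose that it misses a nonzero circuit over $\K:=\F\LL'$ whose size, degree and arity are at most $s$. By Lem.\ref{lem-core}, $P_D$ has a circuit of size $\le D^{\delta/2}$ over $\K$. Since $[\K:\F\LL]\le\lceil\log D\rceil$, Lem.\ref{lem-descent} gives a circuit of size $O(D^{\delta/2}\log^3D)$ over $\F\LL$. For large $s$ this is less than $D^\delta$, contradicting (b).

\smallskip
{\em (c) implies (a).} Let the hitting-sets have at most $s^g$ points for large $s$, with $g$ an integer. Take $m:=g+1$, $\delta:=1$ and $s:=md$, and keep the first $m$ coordinates of each point. For large $d$ this leaves at most $(md)^g<d^m$ points.
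\end{proof}

\begin{proof}[Proof of Thm.\ref{thm-main2}]
A depth-$\Delta$ circuit of size $s$ has degree at most $s^\Delta$. After replacing $s$ by $s^\Delta$, it suffices to hit the depth-$\Delta$ circuits whose size, degree and arity are at most $s$, for large $s$. Choose parameters by Eqn.\ref{eqn-param}. Since $k=O(m^2/\delta)$, there is an absolute $c_0$ with $5k(\Delta+4)\le c_0m^2\Delta/\delta$.

Let $\calH_0\subseteq\LL^m$ be the assumed hitting-set for individual degree $<D$. As in the previous proof, we compute a nonzero $P^*$ over $\LL$, of individual degree $<D$, that vanishes on $\calH_0$.

We claim that $|\LL|\ge D^{\delta/2}$. Otherwise $\prod_{\alpha\in\LL}(x_1-\alpha)$ would be a nonzero polynomial of degree $<D$ that vanishes on $\calH_0$ and has a depth-$2$ circuit of size $O(D^{\delta/2})\le D^\delta$. This is impossible. So we can take $U\subseteq\LL$ and $\K:=\F\LL$, and no descent is needed. We output the explicit set $\calH(P)$.

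If it missed one of the circuits in question, Lem.\ref{lem-core} would give a circuit for $P^*$ over $\K$ of size $\le D^{\delta/2}$ and depth $\le c_0m^2\Delta/\delta$. Then $\calH_0$ would hit $P^*$, a contradiction.
\end{proof}

{\bf Remark.}
If $\F$ has characteristic zero or is algebraically closed, then Lem.\ref{lem-core} applies with $\K=\F$. So for such fields the conclusion of Thm.\ref{thm-main2} also follows from an explicit family, of arity $m$ and individual degree $<d$, that has no circuits of size $\le d^\delta$ and depth $\le c_0m^2\Delta/\delta$.

\section{Growing arity-- Proof of Thm.\ref{thm-main3}}\label{sec-grow}

Here we keep the number of blocks constant and let the blocks grow.

\begin{proof}[Proof of Thm.\ref{thm-main3}]
Put $k:=\lceil8/\delta\rceil$ and $\varepsilon:=\delta/(4ck)$. Choose $m_0$ so that every $m\ge m_0$ satisfies $c+2\le\delta m/4$ and $m^c\le2^{\delta m/4}$. Let $w:=\lceil m/k\rceil$, and add dummy variables so that $P$ has $k$ blocks of $w$ variables. Take $\K:=\F$ and $U:=\{1,\ldots,2^\mu\}$.

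Since $h=d^w\le dN^{1/k}$, we have
$$\Lambda=h^2(wds^k)^c\le N^{2/k}\cdot d^{c+2}\cdot m^c\cdot N^{\varepsilon ck}\le N^\delta ,$$
because each of the four factors is at most $N^{\delta/4}$. In characteristic zero $Q=1$. So Lem.\ref{lem-recon} and the hardness of $P$ show that $\calH(P)$ hits every nonzero circuit whose size, degree and arity are at most $s$.

As $h\le N\le s^{2/\varepsilon}$, both $\mu$ and $\ell\le7\mu^2/r$ are $O_\delta(\log s)$. Also $kw\le m+k$. So Eqn.\ref{eqn-size} gives $|\calH(P)|\le s^{O_\delta(m)}$. Each coordinate of each point is a value of $P$ at integers of $\poly(N)$ bits, which gives the time bound.
\end{proof}

{\bf Remark.}
This applies to tiny circuits of unrestricted depth. Let $g$ be a constant and $2\le d=d(\sigma)\le\sigma^{o(1)}$, and let $m$ be least with $d^m>\sigma^g$. Suppose that size-$\sigma$ circuits of arity $m$ and individual degree $<d$ have explicit hitting-sets of at most $\sigma^g$ points. An annihilator then needs size greater than $\sigma\ge(d^m)^{1/(g+1)}$. Thm.\ref{thm-main3} gives hitting-sets of size $s^{O(\log s/\log d)}$ for general circuits of size and degree $s=\sigma^{\Theta(1)}$. The exponent is $o(\log s)$ as soon as $d$ tends to infinity.

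\section{Conclusion}

Running a design on the lines of a table gives a hitting-set whose analysis takes a constant number of rounds. As a result, bootstrapping reaches polynomial size over every field, both for general circuits and for circuits of constant depth. Some questions remain open.

\smallskip\noindent
Does polynomial bootstrapping hold for formulas, or for branching programs? Step 4 of Lem.\ref{lem-recon} reuses each slice many times, and unfolding it costs as much as writing out $P$.

\smallskip\noindent
Can the depth in the hypothesis of Thm.\ref{thm-main2} be lowered to $\Delta+O(1)$?

\smallskip\noindent
Does the tiny depth-$4$ hypothesis of \cite{AFGS17} imply hitting-sets of size $s^{o(\log s)}$ for VP?

\smallskip\noindent
Does Thm.\ref{thm-main3} hold in small characteristic? The only obstacle in our proof is the factor $Q^{O(m)}$ lost in extracting the root.

\appendix

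\section{Proofs from Sec.\ref{sec-design} and Sec.\ref{sec-const}: Two standard lemmas}\label{app}

\begin{proof}[Proof of Lem.\ref{lem-design}]
Put $n:=\lceil6\mu/r\rceil$ and $\ell:=n\mu$. Since $r\le\mu$, we have $\ell\le7\mu^2/r$. Identify $[\ell]$ with $[\mu]\times[n]$, and identify each word in $[n]^\mu$ with its graph, a subset of size $\mu$. The fraction of words that agree with a given word in at least $r$ positions is at most
$$\binom{\mu}{r}n^{-r}\le\Big(\frac{3\mu}{rn}\Big)^r\le2^{-r}.$$
So, while fewer than $2^r$ words have been chosen, some word agrees with each of them in fewer than $r$ positions. A greedy search through the $n^\mu\le2^\ell$ words therefore finds $s\le2^r$ sets as required.
\end{proof}

\begin{proof}[Proof of Lem.\ref{lem-descent}]
At the cost of a constant factor, assume that all gates have fan-in two and that all constants are at the leaves. Fix a basis of $\K$ over $\K_0$ that contains $1$. Replace each gate by $\rho$ gates computing its coordinates, which lie in $\K_0[\x]$. A sum costs $O(\rho)$. A product is a fixed $\K_0$-bilinear map of the coordinates, and costs $O(\rho^3)$. At the output gate, the coordinate of the basis element $1$ is $f$.
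\end{proof}

\end{document}
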